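\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,framed}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{perturbation}{Perturbation}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\del{\partial}
\def\eps{\varepsilon}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cR{\mathcal R}

\title{Horseshoes in Generic Planar Billiards without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an open and dense set of bounded planar domains with $C^\infty$ boundary, convex or not and with any number of holes, have a hyperbolic periodic billiard trajectory with a transverse homoclinic trajectory. A generic smooth billiard therefore contains a horseshoe and has exponentially many periodic trajectories. This was known for convex tables. For a generic table with non-convex outer wall we also construct a global surface of section, and we show that all but finitely many hyperbolic periodic trajectories have transverse homoclinic trajectories.
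\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, and let a point move inside it at unit speed, bouncing elastically off $\del\Omega$. In a disc or an ellipse this motion is integrable. In a typical table one expects instead to find a horseshoe, which leads to the following problem.

\begin{question}[\textbf{Generic chaos}]\label{q1}
Can every smooth table be approximated by tables whose billiard has a transverse homoclinic trajectory?
\end{question}

For convex tables the answer is yes. There the billiard map is a twist map of an annulus \cite{Bi}, and generic homoclinic trajectories were found in \cite{Ch}, \cite{DOP} and \cite{XZ}. There are versions for convex bodies of any dimension \cite{BDLGT} and for analytic convex tables \cite{BFLS}, and positive metric entropy is now known to be dense among smooth convex tables \cite{Ent}.

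Without convexity much less is known. The billiard map is discontinuous, and a critical point of the length functional may be a polygon which leaves the table. Benci and Giannoni \cite{BG} proved that every smooth table has one periodic trajectory. Very recently Witt \cite{W} obtained infinitely many, with quadratic growth, in disc-like tables having two intersecting two-bounce trajectories that satisfy a non-resonance condition. To our knowledge Question \ref{q1} has remained open for non-convex tables, as has the following weaker one.

\begin{question}[\textbf{Exponential growth}]
Does the number of periodic trajectories of a generic smooth table grow exponentially with the length?
\end{question}

We answer both questions. Let $\cD$ be the space of bounded connected planar domains with $C^\infty$ boundary. We give it the $C^\infty$ topology, writing nearby boundaries as normal graphs over one another. Let $\cN\subset\cD$ be the open set of tables whose outer boundary curve is not convex. A trajectory is \textbf{regular} if it meets the boundary only transversally.

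\begin{maintheorem}\label{main}
The tables having a regular hyperbolic periodic trajectory with a regular transverse homoclinic trajectory form an open and dense subset of $\cD$.
\end{maintheorem}

By Smale's theorem \cite{KH}, each of these tables has a compact invariant set of regular trajectories with positive topological entropy. It also has at least $e^{hL}$ periodic trajectories of length at most $L$, for some $h>0$ and all large $L$. The property in Theorem \ref{main} is $C^2$-open, so the theorem holds as well for $C^r$ tables in the $C^r$ topology, for every $r\geq2$. For non-convex tables we prove more.

\begin{maintheorem}\label{second}
For every table in a residual subset of $\cN$:
\begin{enumerate}
\item the reflection points of periodic trajectories are dense in the boundary;
\item there is a finite set of periodic trajectories which every trajectory meets at bounded time intervals, and the map from one crossing to the next is an area-preserving homeomorphism of a compact surface;
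\item there are infinitely many hyperbolic periodic trajectories, and all but finitely many of them have a regular transverse homoclinic trajectory.
\end{enumerate}
\end{maintheorem}

\begin{center}\textbf{Comparison with Smooth Flows}\end{center}

Horseshoes are $C^\infty$-generic for geodesic flows of positively curved two-spheres \cite{KW} and for three-dimensional Reeb flows \cite{CDHR}. Generic Reeb flows also have global surfaces of section \cite{CM}, \cite{CDHR}. A billiard is a limit of Reeb flows, but these results do not pass to the limit. They give no bound on the periods of the orbits involved, and their perturbations do not come from changing the table. We therefore work with the billiard itself, which raises three difficulties.
\begin{itemize}
\item The billiard flow is only continuous. It is singular along rays tangent to a concave wall and along rays gliding on a convex wall.
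\item There is no evident continuous return map.
\item A homoclinic trajectory found by a topological argument may be singular, and may hit the same boundary point several times.
\end{itemize}
We obtain a return map by drawing finitely many periodic trajectories on the table and recording how the other trajectories cross them. Our main observation is that this works as soon as the reflection points of periodic trajectories are dense in $\del\Omega$. No density in phase space is needed. For the last difficulty we find boundary points which the homoclinic trajectory visits only once, and use them to steer it away from the singularities.

Section \ref{sec_flow} fixes the terminology, and Section \ref{sec_overview} reduces the theorems to four lemmas.

\section{The Billiard Flow and Homoclinic Trajectories}\label{sec_flow}

Let $\nu$ be the inward unit normal of $\del\Omega$ and $\kappa$ its curvature, positive for a disc. Then $\Omega\in\cN$ exactly when every boundary component has a point with $\kappa<0$. A \textbf{trajectory} is a Lipschitz curve $\gamma:\R\to\overline\Omega$ such that
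\begin{equation}\label{eq_traj}
|\dot\gamma|=1\ \text{ a.e.},\qquad \ddot\gamma=\nu(\gamma)\,\mu ,
\end{equation}
where $\mu\geq0$ is a locally finite measure supported on $\gamma^{-1}(\del\Omega)$. The phase space $M$ consists of the unit vectors over $\overline\Omega$, with each vector at the boundary identified with its mirror image. We call its points \textbf{states}.

The next lemma describes the generalized flow of Melrose and Sj\"ostrand \cite{MS}. We prove it from \eqref{eq_traj} in Appendix \ref{app_flow}.

\begin{lemma}\label{lem_flow}
\textup{(a)} If $\Omega_j\to\Omega$ and $\gamma_j$ is a trajectory of $\Omega_j$, then a subsequence converges locally uniformly to a trajectory of $\Omega$, and the measures $\mu_j$ converge weakly to its measure.

\textup{(b)} Suppose the zeros of $\kappa$ are simple. Then every state lies on exactly one trajectory, which depends continuously on the state and the table. In bounded time a trajectory has finitely many contacts with $\del\Omega$. Each is a transversal reflection, a tangency at a point with $\kappa<0$, or a glide along a whole component of $\{\kappa>0\}$.
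\end{lemma}

Almost every state lies on a regular trajectory, and the flow preserves Liouville measure \cite[Ch.~6]{CFS}. A reflection is \textbf{normal} if its angle $\varphi$ with the boundary is $\pi/2$, and \textbf{oblique} otherwise. A trajectory is \textbf{symmetric} if it has a normal reflection, or equivalently if it contains a state and its reverse. A trajectory with two normal reflections is periodic. The \textbf{trace} of a trajectory is its image in $\overline\Omega$.

Along a regular trajectory the linearized motion is described by \textbf{Jacobi fields}. These are continuous functions $J(t)$, affine between reflections, which satisfy at each reflection
\begin{equation}\label{eq_jacobi}
J'(t+)-J'(t-)=-\frac{2\kappa}{\sin\varphi}\,J(t).
\end{equation}

Let $p$ be a regular hyperbolic periodic trajectory. Its stable and unstable manifolds consist of all trajectories, regular or not, which converge to $p$ in the future and in the past. A \textbf{sheet} is the flow-out of a component of $W^s_{loc}(p)\setminus p$ or $W^u_{loc}(p)\setminus p$. A trajectory lying on an unstable sheet of $p$ and a stable sheet of $q$ is \textbf{heteroclinic}, or \textbf{homoclinic} if $p=q$. When it is regular, it makes sense to ask whether the intersection is transverse.

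We will often \textbf{unfold} the table near a boundary point. Let $s$ be arc length along $\del\Omega$ and $d$ the distance to $\del\Omega$, and double the table by allowing $d<0$. A transversally reflected trajectory lifts to a $C^1$ graph $s(d)$. This graph solves a second order equation which is smooth in $(s,s')$ and piecewise smooth in $d$, so it depends differentiably, in the $C^1$ topology, on the initial state. A trajectory close to a tangent state lifts to a graph $d(s)\geq0$ with small Lipschitz constant, by \eqref{eq_normal}. The full preimage of a trajectory near an oblique reflection consists of two $C^1$ \textbf{strands} which cross transversally. Near a normal reflection it consists of one strand.

\section{Overview of the Proof}\label{sec_overview}

\begin{framed}
\begin{center}\textbf{Plan of the proof}\end{center}
\begin{enumerate}
\item \textit{(Generic tables)} We show that generically any heteroclinic trajectory can be replaced by a regular transverse one. \textbf{See Appendix \ref{app_pert}.}
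\item \textit{(Periodic trajectories)} We use symplectic capacities to show that reflection points of periodic trajectories are generically dense. \textbf{See Section \ref{sec_dense}.}
\item \textit{(A surface of section)} We build a section from finitely many periodic trajectories. It could only miss certain two-bounce trajectories, and an area argument rules these out. \textbf{See Section \ref{sec_section}.}
\item \textit{(Homoclinic points)} We show that the stable and unstable branches of the return map intersect, because the section has finite genus. \textbf{See Section \ref{sec_surface}.}
\end{enumerate}
\end{framed}

The first step gives the following lemma. Property (G2) is due to Petkov and Stoyanov.

\begin{lemma}\label{lem_generic}
There is a residual set $\cR\subset\cD$ of tables with these properties.
\begin{itemize}
\item[(G1)] The zeros of $\kappa$ are simple.
\item[(G2)] Every periodic trajectory, other than a boundary component with $\kappa>0$, is regular, and none of its multipliers is a root of unity. Periodic trajectories with different traces have no common reflection point. A non-symmetric one visits each of its reflection points once per period, and a symmetric one runs back and forth along a polygonal path with distinct vertices.
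\item[(G3)] No arc of a local unstable manifold, transverse to the flow, is contained in a stable manifold.
\item[(G4)] Let $p$ and $q$ be hyperbolic, and either equal or with different traces. If an unstable sheet of $p$ meets a stable sheet of $q$, then these sheets meet transversally along some regular trajectory.
\end{itemize}
\end{lemma}

The second step gives:

\begin{lemma}\label{lem_dense}
There is a residual subset $\cR'\subset\cR\cap\cN$ of $\cN$ for which the reflection points of periodic trajectories are dense in the boundary.
\end{lemma}

For the last two steps, let $F$ be a homeomorphism of a compact oriented surface $S$, possibly with boundary. A periodic point is a \textbf{saddle} if its return map is locally topologically conjugate to $(x,y)\mapsto(\lambda x,y/\lambda)$, $|\lambda|>1$, on a plane or half-plane. It is \textbf{irrationally elliptic} if in some chart its return map is smooth, with eigenvalues of modulus one which are not roots of unity. A \textbf{connection} is an unstable branch of a saddle which is also a stable branch of a saddle. We call $F$ \textbf{admissible} if
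\begin{itemize}
\item it preserves the orientation and a finite measure which is positive on open sets;
\item each periodic point is a saddle or irrationally elliptic, and only finitely many lie on $\del S$;
\item no branch of an interior saddle is a connection.
\end{itemize}

\begin{lemma}\label{lem_section}
For $\Omega\in\cR'$ there is a finite set $\Gamma$ of periodic trajectories which every trajectory meets at bounded time intervals. The crossings with $\Gamma$ form a compact surface $S$, and the map $F$ to the next crossing is admissible. The orbits of $F$ in the interior of $S$ correspond bijectively to the trajectories not in $\Gamma$.
\end{lemma}

\begin{lemma}\label{lem_surface}
Let $F$ be admissible.

\textup{(a)} If $F$ has infinitely many periodic points, then it has infinitely many saddles.

\textup{(b)} Every infinite set of interior saddles contains either a saddle with a homoclinic point, or two saddles $z,z'$ such that $W^u(z)$ meets $W^s(z')$ and $W^u(z')$ meets $W^s(z)$.
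\end{lemma}

\begin{center}\textbf{Proof of Theorems \ref{main} and \ref{second}}\end{center}

\begin{proof}
Let $\Omega\in\cR'$. Parts (1) and (2) of Theorem \ref{second} are Lemmas \ref{lem_dense} and \ref{lem_section}. By (1) there are infinitely many periodic trajectories, so by Lemma \ref{lem_surface}(a) infinitely many are hyperbolic. Suppose that infinitely many of these have no regular transverse homoclinic trajectory. Choose among them infinitely many outside $\Gamma$ with different traces, and one point of $S$ on each. By Lemma \ref{lem_surface}(b) and (G4), either one of them has a regular transverse homoclinic trajectory, or two of them form a regular transverse heteroclinic cycle. By the lambda lemma the second case implies the first. This contradiction proves (3).

Now let $\Omega\in\cR\setminus\cN$. By (G1) its outer wall has positive curvature. Lazutkin's theorem \cite{L} gives invariant curves with irrational rotation numbers arbitrarily close to that wall. Two of them bound an annulus of trajectories which avoid the holes. The billiard map on this annulus has infinitely many periodic points by the Poincar\'e--Birkhoff theorem, and it is admissible by (G2) and (G3). The same argument gives a regular transverse homoclinic trajectory.

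The set in Theorem \ref{main} therefore contains the residual set $\cR'\cup(\cR\setminus\cN)$. It is open, because the billiard map is smooth near the closure of a regular homoclinic orbit and transverse intersections persist.
\end{proof}

\section{Finding Periodic Trajectories}\label{sec_dense}

Here we prove Lemma \ref{lem_dense}. We combine Irie's closing argument \cite{I} with the approximation of billiards by steep potentials \cite{BG}, \cite{AM}.

We use the capacities $c_k$, $k\geq1$, of Hutchings \cite{H}. They are monotone under symplectic embeddings of four-manifolds, and $c_k(X,r\omega)=r\,c_k(X,\omega)$. For a compact domain $X\subset\R^4$ with smooth boundary they are finite, and $c_k(X)^2/k\to4\operatorname{vol}(X)$. If such an $X$ is a Liouville domain, then $c_k(X)$ is a finite sum of actions of closed Reeb orbits on $\del X$.

Fix a smooth function $h$ with $h(0)=2$, $h'<0$ on $[0,1)$ and $h=0$ on $[1,\infty)$. For small $\eps$ put $U=h(d/\eps)$ and
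\[
X_\eps=\{(x,\xi)\in\Omega\times\R^2:\ |\xi|^2+U(x)\leq1\},\qquad c_k(\Omega)=\lim_{\eps\to0}c_k(X_\eps).
\]
The compact sets $X_\eps$ increase as $\eps\to0$, and every compact subset of $\Omega\times\{|\xi|\leq1\}$ lies in one of them. Two nearby tables are related by a diffeomorphism which is $C^1$-close to the identity. Its cotangent lift changes $|\xi|$ by a factor close to $1$, so $c_k(\Omega)$ is continuous in $\Omega$. By monotonicity and the volume formula, if $\Omega'$ has smaller area than $\Omega$, then $c_k(\Omega')<c_k(\Omega)$ for large $k$.

\begin{lemma}\label{lem_spectral}
The number $c_k(\Omega)$ is a finite sum of lengths of closed trajectories, possibly iterated. These lengths are at least a constant $a_0>0$ which is locally uniform in $\Omega$.
\end{lemma}

\begin{proof}
The characteristics of $\del X_\eps$ solve $\dot x=\xi$, $\dot\xi=-\frac12\nabla U$. On this vector field the primitive $\xi\,dx-\eta\,d\langle\xi,\nabla U\rangle$ takes the value
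\[
|\xi|^2+\eta\big(\tfrac12|\nabla U|^2-D^2U(\xi,\xi)\big),
\]
which is positive on $\del X_\eps$ for small $\eta>0$. Thus $X_\eps$ is a Liouville domain. A closed orbit of period $T$ has action $A=\int_0^T|\dot x|^2dt\leq T$.

Let $N$ be a smooth vector field equal to $\nabla d$ near $\del\Omega$. Then
\[
\tfrac{d}{dt}\langle\dot x,N(x)\rangle=|\ddot x|+\langle DN\,\dot x,\dot x\rangle,\qquad\text{so}\qquad\int_0^T|\ddot x|\,dt\leq CA .
\]
Where $U\geq\delta$ we have $|\ddot x|\geq c_\delta/\eps$, so the orbit spends time at most $C_\delta\,\eps A$ there. Since $\dot x$ has mean zero, $\max|\dot x|\leq CA$. If $A<a_0:=1/(2C)$, then $U\geq3/4$ on the whole orbit and $T\leq C_{3/4}\,\eps T$, which is impossible for small $\eps$.

Hence $c_k(X_\eps)$ is the total action of boundedly many orbits. Along a subsequence $\eps\to0$ their actions converge, $T-A\to0$, and $|\dot x|\to1$ in measure. The velocities have bounded variation, so we may assume that they converge in $L^1$. The limits satisfy \eqref{eq_traj}, and their lengths add up to $c_k(\Omega)$.
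\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_dense}]
Identify the boundaries of nearby tables, and fix an open boundary arc $I$. Having a regular nondegenerate periodic trajectory which reflects in $I$ is an open condition. By Baire's theorem it suffices to show that it is dense in $\cN$.

Take $\Omega_0\in\cR\cap\cN$. By (G2), the set $\Sigma$ of finite sums of lengths of its closed trajectories is countable. Let $\Omega_t\subset\Omega_0$, $0\leq t\leq1$, be obtained by pushing a compact subarc of $I$ slightly inward. For large $k$ the continuous function $t\mapsto c_k(\Omega_t)$ is not constant, so $c_k(\Omega_t)\notin\Sigma$ for some $t$.

Choose $\Omega^j\in\cR\cap\cN$ converging to $\Omega_t$, and suppose that none has a periodic trajectory reflecting in $I$. By Lemmas \ref{lem_spectral} and \ref{lem_flow}(a), $c_k(\Omega_t)$ is a sum of lengths of closed trajectories of $\Omega_t$ whose measures $\mu$ vanish while they are near the dent. These curves satisfy \eqref{eq_traj} for $\Omega_0$ too. So $c_k(\Omega_t)\in\Sigma$, a contradiction.
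\end{proof}

\section{Constructing the Surface of Section}\label{sec_section}

In this section we fix $\Omega\in\cR'$ and prove Lemma \ref{lem_section}. For geodesic flows, sections lying over a net of closed geodesics go back to Birkhoff \cite{Bi} and Fried \cite{F}; see also \cite{CKMS}.

\subsection{Choosing the net}
The two-bounce trajectories form a compact set, and by (G2) a finite one. Let $\cP$ be the set of all other periodic trajectories. Each member of $\cP$ has an oblique reflection, and the reflection points of members of $\cP$ are dense. A \textbf{waist} is a two-bounce trajectory whose trace meets no member of $\cP$. We will eventually show that there are no waists.

\begin{lemma}\label{lem_cross}
\textup{(a)} Every trajectory other than a waist crosses some member of $\cP$ transversally at an interior point of $\Omega$.

\textup{(b)} A waist $\sigma$ is a limit, from each side, of segments of members of $\cP$. It is hyperbolic, with one local stable sheet and one local unstable sheet on each side.
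\end{lemma}

\begin{proof}
(a) Suppose first that $\gamma$ has an oblique reflection at $x$. Choose members of $\cP$ which reflect at points $x_j\to x$ and do not pass through $x$. This is possible by (G2). We may assume that their states at $x_j$ converge. In the unfolded picture the limit direction is transverse to at least one of the two strands of $\gamma$. For large $j$ the chosen trajectory therefore crosses that strand transversally near $x$. The crossing is not at $x$, so it is in the interior.

Suppose next that $\gamma$ has no oblique reflection. If it has two normal reflections, then it is periodic, hence regular, hence a two-bounce trajectory. It is not a waist, so it meets a member of $\cP$, and by (G2) it does so transversally in the interior. Otherwise a half of $\gamma$ has no reflections and must glide infinitely often. There are finitely many convex arcs, so $\gamma$ is periodic, contrary to (G2).

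(b) Choose members of $\cP$ with reflection points converging to an end of $\sigma$ from the given side. They do not meet $\sigma$, so by the argument above their states converge to the normal state. Thus they follow $\sigma$, on the given side, for longer and longer times in both directions. A subsequence of their normalized displacements converges to a nonzero Jacobi field along $\sigma$ which never changes sign.

If the multipliers were non-real or negative, every nonzero Jacobi field would change sign. So $\sigma$ is hyperbolic with positive multipliers. The dominant part of our field at $+\infty$ or $-\infty$ is an unstable or stable Jacobi field without sign changes, and therefore without zeros. Time reversal exchanges the stable and unstable fields, so neither has zeros. This gives the position of the sheets.
\end{proof}

Enclose each waist $\sigma$ in a strip $R_\sigma\subset\overline\Omega$ bounded by two of the segments from (b). The waist divides $R_\sigma$ into two sides, which we label $\pm$. We take the strips disjoint, and so thin that any half-trajectory in $R_\sigma$ lies on $\sigma$ or on one of its local sheets. This is possible by Lemma \ref{lem_flow}. In particular, any trajectory other than $\sigma$ which visits $R_\sigma$ meets one of the two segments.

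The states lying over the complement of the open strips form a compact set, and a transversal interior crossing is an open condition. So there is a finite set $\Gamma\subset\cP$, closed under reversal and containing the sides of the strips, whose trace is met by every trajectory except the waists.

\subsection{The surface of crossings}
The flow is smooth near the orbits of $\Gamma$. Blow each of them up to a torus, whose points are pairs consisting of a state and a nonzero Jacobi field up to positive multiples. The flow extends to the resulting compact space $\widehat M$.

Near each point of $\overline\Omega$ the trace of $\Gamma$ consists of finitely many strands with distinct tangents, after unfolding if the point is on the boundary. We define the \textbf{multiplicity} $m(z)$ of $z\in\widehat M$ as follows. If $z$ is not on a torus, $m(z)$ is the number of strands through its base point. If $z$ is on a torus, we count the strands other than its own, and add $1$ if its Jacobi field vanishes at that moment. A \textbf{crossing} is a moment with $m>0$, counted $m$ times. We claim:
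\begin{itemize}
\item[$(*)$] For each $z$ and each small $\eta>0$, every orbit starting close enough to $z$ has exactly $m(z)$ crossings in the time interval $(-\eta,\eta)$.
\end{itemize}
Indeed, a strand through the base point to which the orbit of $z$ is transverse is met exactly once by each nearby orbit. This includes the case where $z$ is tangent to $\del\Omega$, since the nearby orbits are then graphs of small slope. If the orbit of $z$ is not transverse to a strand, then it runs along it, so $z$ is on a torus. In that case the normalized displacements of nearby orbits from the strand converge in $C^1$ to the linearized displacement. The latter vanishes where the Jacobi field of $z$ does, and its zeros are simple. This proves $(*)$.

Now set
\[
S=\{(z,j):\ z\in\widehat M,\ 1\leq j\leq m(z)\}.
\]
The points of $S$ on an orbit are ordered by time and then by $j$. Let $F$ send each point to the next one, when there is one.

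Through each $z\in\widehat M$ there is a local transversal $\Delta$, which is a disc, or a half-disc if $z$ is on a torus. It is obtained by flowing a smooth transversal over the interior of $\Omega$. Sending $z'\in\Delta$ to its $j$-th crossing in $(-\eta,\eta)$ gives a chart at $(z,j)$. The $m(z)$ charts at $z$ are disjoint and contain all points of $S$ lying over a neighborhood of $z$. It follows that $S$ is a compact topological surface, with boundary lying over the tori.

In these charts, $F$ and the transition maps are holonomies of the flow. They preserve the flux of Liouville measure, which we call \textbf{area}. They also preserve orientation, since they are smooth and symplectic near regular trajectories, which are dense.

Every component of $S$ meets $\del S$. To see this, note that almost every point of $S$ is based at an interior point lying on a single strand. Rotating the velocity until it is parallel to that strand gives a path to $\del S$.

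Orbits on the tori have a crossing at each oblique reflection, so the only orbits without crossings are the waists. If a point of $S$ has no next crossing, then by $(*)$ its $\omega$-limit set is a waist $\sigma$, and its forward half-trajectory lies in $R_\sigma$. Each stable sheet of $\sigma$ is a circle of trajectories, and by $(*)$ their last crossings form a Jordan curve $C^s_{\sigma,\pm}$ in the interior of $S$. Likewise the first crossings of the unstable sheets form Jordan curves $C^u_{\sigma,\pm}$. Writing $C^s$ and $C^u$ for their unions, we obtain a homeomorphism
\[
F:S\setminus C^s\to S\setminus C^u .
\]

\subsection{Removing the waists}
The analogue of the next lemma for Reeb flows is proved with Stokes' theorem \cite{CDR}, \cite{CO}. Our curves are only continuous, so we argue differently.

\begin{lemma}\label{lem_area}
Every unstable sheet of a waist meets a stable sheet of a waist.
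\end{lemma}

\begin{proof}
Suppose that this fails for the sheet on side $+$ of $\sigma_0$. Then $C_n=F^n(C^u_{\sigma_0,+})$, $n\geq0$, are pairwise disjoint Jordan curves which miss $C^s$. For $n\geq1$ they also miss $C^u$.

For $z\in S\setminus C^u$ and a waist $\sigma$, consider the piece of trajectory from $F^{-1}(z)$ to $z$. If it meets $\sigma$, then it lies in $R_\sigma$. Let $i_\sigma(z)\in\{0,\pm1\}$ be its algebraic intersection number with $\sigma$, positive for a passage from $-$ to $+$. The function $i_\sigma$ is locally constant and vanishes on $\del S$. Its integral is zero, because the Liouville flux through $\sigma$ is the same in both directions.

If $z$ is close to $C^u_{\sigma,\pm}$, then this piece is long, lies in $R_\sigma$, and ends on side $\pm$. Its starting point is close to $C^s_{\sigma,+}$ or to $C^s_{\sigma,-}$, according to the side on which it starts.

We construct locally constant functions $\psi_n:S\setminus C_n\to\Z$ which vanish on $\del S$. Put $\psi_0=\max(i_{\sigma_0},0)$. It vanishes near every curve of $C^u$ other than $C_0$, and we extend it by zero to those curves. Its integral $A$ is positive. Given $\psi_n$, let $a_\sigma^\pm$ be its constant value near $C^s_{\sigma,\pm}$, and put
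\[
\psi_{n+1}=\psi_n\circ F^{-1}+\sum_\sigma\,(a^+_\sigma-a^-_\sigma)\,i_\sigma .
\]
Near $C^u_{\sigma,\pm}$ this equals $a_\sigma^\pm$, whichever side the piece starts on. So $\psi_{n+1}$ extends to a locally constant function on $S\setminus C_{n+1}$. It vanishes on $\del S$ and has integral $A$.

Since every component of $S$ meets $\del S$, at most one component $D_n$ of $S\setminus C_n$ misses $\del S$. As $A>0$, this component exists and $\psi_n$ is a positive multiple of its indicator function. The multiple is $1$ for $n=0$. It is $1$ for all $n$, because $\psi_{n+1}-\psi_n\circ F^{-1}$ is constant near $C_{n+1}$. Thus every $D_n$ has area $A$.

The regions $D_n$ miss $\del S$ and have disjoint boundary curves, so any two are disjoint or strictly nested. Their areas are equal, so they are disjoint. This is impossible, as $S$ has finite area.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_section}]
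Suppose that there is a waist. By Lemma \ref{lem_area} and (G4), from each unstable sheet of a waist a regular transverse heteroclinic trajectory leads to a stable sheet of a waist. Continue from the unstable sheet on the \emph{opposite} side of that waist, and repeat. There are finitely many sheets, so we obtain a cycle. By the shadowing lemma some member of $\cP$ follows this cycle closely. It passes from one side of a waist to the other inside the strip, so it meets the waist, a contradiction.

Hence $F$ is a homeomorphism of $S$, and by compactness the time between crossings is bounded. At an interior periodic point the return map is the Poincar\'e map of a periodic trajectory. By (G2) the point is a saddle or irrationally elliptic. The periodic points on $\del S$ come from the eigendirections of the hyperbolic members of $\Gamma$. They are finite in number, and they are saddles, as one sees by blowing up a $C^1$ linearization. Finally, (G3) excludes connections of interior saddles.
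\end{proof}

\section{Finding Homoclinic Points on the Surface}\label{sec_surface}

We now prove Lemma \ref{lem_surface}. Passing to a power of $F$ and a suitable component, we assume that $S$ is connected.

\begin{proof}[Proof of \textup{(a)}]
Suppose that there are finitely many saddles. Under any iterate fixing them, saddles have index at least $-1$ and irrationally elliptic points have index $1$. So there is $n_0$ such that the Lefschetz number of $F^n$ exceeds $2$ for every multiple $n$ of $n_0$. By Dirichlet's approximation theorem, for some such $n$ all eigenvalues of $F^n$ on $H_1(S;\R)$ have positive real part. For this $n$ the Lefschetz number is at most $2$, a contradiction.
\end{proof}

For (b) we use two results of Mather \cite{Ma}, in the form proved by Oliveira and Contreras for measure-preserving homeomorphisms of surfaces with boundary. For admissible $F$ they give the following.
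\begin{itemize}
\item The four branches of an interior saddle $z$ have the same closure $K(z)$, and each branch accumulates on $z$ through all four quadrants (\cite[Cor.~4.9]{OC1}; see also \cite[\S2.1]{CO}).
\item A branch which meets a compact connected set invariant under a power of $F$ is contained in that set \cite{OC2}.
\end{itemize}
The rest of the argument adapts those of Oliveira \cite{O} and of Le Calvez and Sambarino \cite{LS}, which are written for diffeomorphisms.

\begin{proof}[Proof of \textup{(b)}]
If a saddle $z'$ lies in $K(z)$, then $K(z)$ contains other points arbitrarily close to $z'$. Being closed and invariant under a power of $F$, it meets a branch of $z'$. Hence $K(z')\subset K(z)$. Let $b=\dim H_1(S;\Z/2)$. By Ramsey's theorem our set contains one of the following:
\begin{itemize}
\item[(I)] saddles $z_1,\dots,z_{b+3}$ with $K(z_1)\supset\dots\supset K(z_{b+3})$;
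\item[(II)] saddles $z_1,\dots,z_{b+1}$ with $z_j\notin K(z_i)$ for all $i\neq j$.
\end{itemize}
Replace $F$ by a power fixing these points and their branches. Choose disjoint charts at the $z_j$, containing $[-4,4]^2$, in which $F(x,y)=(2x,y/2)$. In case (II) choose the chart at $z_j$ disjoint from $K(z_i)$ for $i\neq j$.

In case (I), suppose that an unstable branch $U$ of $z_1$ is disjoint from a stable branch $V$ of $z_2$. We let $Q$ be any of the four closed quadrants of $[-1,1]^2$ at a point $z_j$ with $j\geq3$. In case (II), suppose that no $z_j$ has a homoclinic point. For each $j$ we let $U,V$ be the branches of $z_j$ containing the positive semi-axes, and $Q=(0,1]^2$. In each case we will find $b+1$ independent homology classes.

\smallskip
\emph{Closing segments.} Choose compact initial arcs $U_0,V_0$ of the two branches, so long that each contains a point with $|xy|<1/4$ in every $Q$ considered. For $a\in\Z$ put $U_a=F^a(U_0)$ and $V_a=F^a(V_0)$. Thus $U_a$ increases and $V_a$ decreases with $a$. The sets $U_a\cap Q$ and $V_a\cap Q$ are compact. In case (II) this holds because the branches are injective and disjoint, so they do not return to the axes.

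Let $u(a)$ and $v(a)$ be the minima of $|xy|$ on these two sets, with $\min\emptyset=\infty$. Then $\min(u(a),v(a))<1/4$ for every $a$, and there is a least integer $a_Q$ with $u(a_Q)<v(a_Q)$. We claim that, apart from the origin in case (II):
\begin{itemize}
\item for $a\geq a_Q$, some segment with $|y|>|x|$ joins the origin to $U_a$ and misses $V_a$;
\item for $a\leq a_Q$, some segment with $|x|>|y|$ joins the origin to $V_a$ and misses $U_a$.
\end{itemize}
Both point into the quadrant of $Q$. We call them a $u$-segment and an $s$-segment.

For the first claim, take a point of $U_a\cap Q$ with $|xy|=u(a)$. It is not on the $x$-axis, so after iterating backward we may assume $|y|\geq1/2>|x|$. On the segment from the origin to it we have $|xy|\leq u(a)<v(a)$. For the second claim, note that $v(a-1)\leq u(a-1)$. In the same way, take a point of $V_{a-1}\cap Q$ with $|xy|=v(a-1)$ and $|x|\geq1/2>|y|$. It is not in $U$. The other points of the segment from the origin to it have smaller $|xy|$, or in case (I) may lie on the $x$-axis. So this segment misses $U_{a-1}$, and its image under $F$ is the required one.

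\smallskip
\emph{Case} (I). For $j\geq3$ arrange the four numbers $a_Q$ in a $2\times2$ array according to the positions of the quadrants. Let $a_j$ be the larger of the two row minima. Every row meets every column, so $a_j$ is at most each column maximum. At $a=a_j$ we therefore have an upward and a downward $u$-segment, and a leftward and a rightward $s$-segment. Close the first pair by a subarc of $U_{a_j}$ to a loop $\alpha_j$, and the second pair by a subarc of $V_{a_j}$ to a loop $\beta_j$. These loops meet only at $z_j$, where they cross.

If $i\neq j$ and $a_i\leq a_j$, then $U_{a_i}\subset U_{a_j}$ misses the $s$-segments at $z_j$, and $V_{a_j}\subset V_{a_i}$ misses the $u$-segments at $z_i$. Hence $\alpha_i\cap\beta_j=\emptyset$. Ordered by the $a_j$, the matrix of mod $2$ intersection numbers $\alpha_i\cdot\beta_j$ is triangular with ones on the diagonal. Its size is $b+1$, a contradiction. So $W^u(z_1)$ meets $W^s(z_2)$, and the same argument applies with $z_1$ and $z_2$ exchanged.

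\smallskip
\emph{Case} (II). At $a=a_Q$ both segments exist. Close them along $U_a$ and $V_a$ to loops $\alpha_j$ and $\beta_j$ through $z_j$. These meet only at $z_j$. There the $x$-axis, the $s$-segment, the $u$-segment and the $y$-axis occur in this order, so the loops cross. For $i\neq j$ we have $W^u(z_i)\cap W^s(z_j)=\emptyset$, since $z_j\notin K(z_i)$. By the choice of charts, $\alpha_i\cap\beta_j=\emptyset$. The intersection matrix is the identity of size $b+1$, again a contradiction.
\end{proof}

\appendix

\section{Perturbations and Generic Tables}\label{app_pert}

This appendix proves Lemma \ref{lem_generic}. Property (G1) is open and dense by transversality. Property (G2) is residual by the theorems of Petkov and Stoyanov: see \cite[Ch.~6]{PS} for reflection points, tangencies and multipliers, and \cite{PS1}, \cite[Ch.~8]{PS} for the absence of periodic trajectories containing both segments and boundary arcs.

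For (G3) and (G4) we use two local perturbations. The second, which changes the curvature while keeping a trajectory fixed, is used for convex tables by Donnay \cite{D} and Callis \cite[App.~A]{C}. The private points defined below play the role of the injectivity condition of \cite{C}.

\begin{perturbation}\label{pert_steer}
Suppose that a line $\ell_-$ is reflected obliquely into $\ell_+$ at $x$, and fix a neighborhood of $x$. For $\ell'_\pm$ close to $\ell_\pm$ there is a table, equal to $\Omega$ outside this neighborhood, which reflects $\ell'_-$ into $\ell'_+$. It tends to $\Omega$ as $\ell'_\pm\to\ell_\pm$.
\end{perturbation}

\begin{proof}
The lines $\ell'_\pm$ meet at a point near $x$, where the reflection law prescribes a tangent. We obtain this point and tangent by adding to the local graph of $\del\Omega$ a small affine function times a fixed cutoff.
\end{proof}

\begin{perturbation}\label{pert_curv}
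Let $J$ be a Jacobi field along a regular trajectory $\gamma$, or along a part of one. Let $x$ be an isolated point of its set of reflection points, visited at finitely many times $t_i$, with some $J(t_i)\neq0$. There are arbitrarily small perturbations near $x$ which keep $\gamma$, and after which the Jacobi field equal to $J$ before the visits is not proportional to $J$ after them.
\end{perturbation}

\begin{proof}
Add $\eps(s-s_x)^2/2$ times a cutoff of small support to the local graph. This keeps $\gamma$ and changes $\kappa(x)$ by $\eps$. By \eqref{eq_jacobi}, the Wronskian of the old and new fields changes only at the times $t_i$. Its final value is
\[
-2\eps\sum_i\frac{J(t_i)^2}{\sin\varphi_i}+O(\eps^2)\neq0 .\qedhere
\]
\end{proof}

The same proof applies to the family of rays leaving the boundary normally, with $x$ the starting point of $\gamma$. The initial condition $J'=-\kappa J$ then contributes the term $-\eps J(0)^2$, which has the same sign as the others.

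If $\gamma$ lies on an unstable sheet of $p$, and either is heteroclinic or is stopped at a finite time, then a suitable $x$ exists for its unstable Jacobi field. Indeed, the unstable field of $p$ cannot vanish at two consecutive reflections. Take a reflection point of $p$ where it is nonzero, and let $x$ be a nearby reflection point of $\gamma$ far in the past.

We also need a remark on a symmetric hyperbolic $p$. It visits a point $y$ of normal reflection once per period. Reversal about this reflection exchanges the stable and unstable Jacobi fields. They are independent, so neither vanishes at $y$. Together with (G2), this shows that every hyperbolic $p$ has a reflection point, visited once per period, near which its local unstable manifold is a graph over the boundary. The same holds for the local stable manifold.

\begin{lemma}\label{lem_H}
A residual set of tables has the following properties.
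\begin{itemize}
\item[(H1)] Let $p$ be hyperbolic and not symmetric, with multiplier $\lambda$. At two consecutive reflections, the values $J^u_0,J^u_1,J^s_0,J^s_1$ of its unstable and stable Jacobi fields are nonzero, and $|J^u_1J^s_0/(J^u_0J^s_1)|$ is not an integer power of $|\lambda|$.
\item[(H2)] No trajectory on a stable or unstable manifold glides.
\item[(H3)] Regular trajectories are dense among the rays leaving $\del\Omega$ normally, and \textup{(G3)} holds.
\end{itemize}
\end{lemma}

\begin{proof}
The pairs consisting of a table and a regular hyperbolic periodic trajectory are covered by countably many open sets on which the trajectory and its local invariant manifolds vary continuously. So we may fix the periodic trajectories involved. To show that a locally closed set of tables is nowhere dense, it suffices to perturb out of it each member satisfying (G1) and (G2).

(H1) The trajectory has $n\geq3$ distinct reflection points, and we can vary their curvatures $\kappa_0,\dots,\kappa_{n-1}$ independently while keeping it. By \eqref{eq_jacobi}, the values of a Jacobi field at the reflections satisfy $J_n=AJ_0+BJ_1$, where $A$ and $B$ are nonconstant polynomials in $\kappa_1,\dots,\kappa_{n-1}$. The trace of the monodromy is affine in $\kappa_0$, with slope a nonzero multiple of $B$. Arrange that $B\neq0$ and $A\notin\{0,\pm1\}$. Then $J_0^u,J_0^s\neq0$, and
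\[
\frac{J^u_1}{J^u_0}=\frac{\lambda-A}{B},\qquad \frac{J^s_1}{J^s_0}=\frac{\lambda^{-1}-A}{B}.
\]
The quotient of these is a rational function of $\lambda$ with a zero at $A$, so it is not identically $\pm\lambda^m$. Varying $\kappa_0$ changes $\lambda$ and keeps $A,B$. Thus for each $m$ the required condition is open and dense.

(H2) By reversal we need only consider stable manifolds. A gliding trajectory on a stable manifold passes tangentially through an inflection point. Fix such a tangent state, a hyperbolic $q$, a small closed neighborhood of $q$, and an integer $T$. The tables for which the trajectory $\gamma$ of this state stays in the neighborhood after time $T$ form a closed set, by Lemma \ref{lem_flow}.

For such a table, take a reflection point $y$ of $q$ as in the remark above. The late reflection points of $\gamma$ near $y$ are distinct. Choose a very late one, $x$, which is not an inflection point or an earlier point of reflection or tangency. Tilt the boundary slightly at $x$, within a neighborhood avoiding all other such points and $q$. The path of $\gamma$ up to this reflection is unchanged, except that a gliding arc through $x$ may be slightly deformed. The outgoing ray is no longer on the local stable manifold, so it leaves the neighborhood of $q$.

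(H3) Let $\mathcal A$ be an arc of normal rays, or an arc of a local unstable sheet transverse to the flow. Let $\mathcal B$ be an arc of lines tangent to $\del\Omega$ at points with $\kappa<0$. When $\mathcal A$ is unstable we also allow $\mathcal B$ to be an arc of a local stable manifold. We take compact arcs with rational parameter intervals, and fix $n\geq0$. Consider the tables for which all rays of $\mathcal A$ make $n$ regular reflections and then belong to $\mathcal B$. They form a locally closed set.

For such a table, an interior ray of $\mathcal A$ carries a nonzero Jacobi field tangent to both families. Perturbation \ref{pert_curv} keeps the ray and makes the families transverse along it. Here we use that a field tangent to the family of tangent lines is one vanishing at the point of tangency, a condition which does not involve the curvature. So each of these countably many sets is nowhere dense, and we discard them all.

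Now consider the first non-regular contact of a ray of $\mathcal A$. The rays for which it occurs where $\kappa<0$ form a meagre set. Those for which it occurs at an inflection point form a countable set. So regular rays are dense in $\mathcal A$. Finally, if an unstable arc lay in a stable manifold, then by Baire's theorem a subarc would reach the local stable manifold within a fixed time. The rays near a regular ray of that subarc would form a family of the kind just excluded.
\end{proof}

Assume (G1), (G2) and (H1)--(H3). Let $\gamma$ be heteroclinic from $p$ to $q$, where $p$ and $q$ are equal or have different traces. By (H2) it does not glide, and it has finitely many tangencies. Call an oblique reflection point of $\gamma$ \textbf{private} if it is not on $p$ or $q$ and $\gamma$ passes through it only once. For symmetric $\gamma$ we mean once in each half.

\begin{lemma}\label{lem_private}
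There are private points arbitrarily far in the past and in the future of $\gamma$.
\end{lemma}

\begin{proof}
By reversal it suffices to treat the past. Take a reflection point $y$ of $p$, visited once per period, near which $W^u_{loc}(p)$ is a graph. The reflection points of $\gamma$ near $y$ in the far past are distinct, oblique and different from $y$, and they converge to $y$. All but finitely many are private, unless infinitely many are visited again in the far future. If $p$ and $q$ have different traces, this is excluded by (G2).

If $p=q$ is symmetric, take for $y$ a point of normal reflection. The reverses of the future visits lie on $W^u_{loc}(p)$, which is a graph. So if a past and a future visit share a point, their states are reverses of each other. Then $\gamma$ is symmetric and visits the point once in each half.

If $p=q$ is not symmetric, take the two points $y_0,y_1$ from (H1). The distances from $y_k$ of the $j$-th past and future visits are
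\[
(c^u+o(1))\frac{|J^u_k|}{\sin\varphi_k}|\lambda|^{-j}
\qquad\text{and}\qquad
(c^s+o(1))\frac{|J^s_k|}{\sin\varphi_k}|\lambda|^{-j},
\]
where $|\lambda|>1$ and $c^u,c^s>0$ do not depend on $k$. Infinitely many coincidences near $y_k$ force $c^u|J^u_k|/(c^s|J^s_k|)$ to be an integer power of $|\lambda|$. By (H1) this cannot hold for both $k=0$ and $k=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_generic}]
Only (G4) remains. Given two sheets, continued over an open set of tables, let $\mathcal O$ be the set of tables for which they meet transversally along a regular trajectory. It is open, so its frontier is nowhere dense. Let $\cR$ consist of the tables which satisfy (G1), (G2), (H1)--(H3) and lie on none of these countably many frontiers. Suppose that for $\Omega\in\cR$ the two sheets share a trajectory $\gamma$. It suffices to show that $\Omega\in\overline{\mathcal O}$.

If $\gamma$ is not symmetric, choose private points $x_-$ in the past and $x_+$ in the future, with all tangencies occurring between them. Choose small neighborhoods of $x_\pm$ which the rest of $\gamma$ avoids. The flow is continuous and regular trajectories are dense. So the part of $\gamma$ from just after $x_-$ to just before $x_+$ is a limit of regular pieces of trajectory. Perturbation \ref{pert_steer}, applied at $x_-$ and $x_+$, joins such a piece to the two unchanged tails of $\gamma$.

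If $\gamma$ is symmetric, use (H3) to approximate its forward half by a regular normal ray, and join this ray to the tail at one late private point. The backward half follows by symmetry.

In both cases an arbitrarily small perturbation gives a regular trajectory on the two sheets. If the intersection is not transverse, Perturbation \ref{pert_curv} makes it so.
\end{proof}

\section{Continuity of the Billiard Flow}\label{app_flow}

\begin{proof}[Proof of Lemma \ref{lem_flow}]
(a) Let $N$ be a smooth vector field extending $\nu$. Integrating $\frac{d}{dt}\langle\dot\gamma_j,N(\gamma_j)\rangle$ bounds $\mu_j$ on bounded intervals. The velocities therefore have locally bounded variation, uniformly in $j$. A subsequence converges almost everywhere, and \eqref{eq_traj} passes to the limit.

(b) Near the boundary, let $w=(1-\kappa d)\dot s$ be the tangential velocity and put $k=\kappa w^2/(1-\kappa d)$. Equation \eqref{eq_traj} gives
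\begin{equation}\label{eq_normal}
\dot w=\kappa\dot s\dot d,\qquad \ddot d=\mu-k,\qquad \dot d^{\,2}=1-w^2,\qquad \tfrac{d}{dt}\big(\dot d^{\,2}\big)=-2k\dot d .
\end{equation}
So $w$, $k$ and $\dot d^{\,2}$ are Lipschitz. A contact with $\dot d^{\,2}>0$ is an isolated elastic reflection. Consider a contact with $\dot d=0$ at time $0$, and small $|t|$.

If $\kappa<0$, then $d$ is strictly convex, so $d>0$ for $t\neq0$ and the trajectory is straight. If $\kappa>0$, then $E=\dot d^{\,2}/2+kd$ satisfies $|\dot E|=|\dot k|d\leq CE$. Hence $E=0$ and the trajectory glides.

If $\kappa=0$, we may reverse time so that $\dot k\geq c>0$. For $t<0$ the trajectory is straight, as before. For $t>0$, \eqref{eq_normal} gives $|\dot d|\leq Ct^2$, so $E/k\to0$ as $t\to0$. Moreover
\[
\tfrac{d}{dt}(E/k)=-\dot k\,\dot d^{\,2}/(2k^2)\leq0 .
\]
Hence $E=0$ for $t>0$, and the trajectory glides.

This proves uniqueness and shows that contacts do not accumulate. Existence follows from (a) and the density of regular trajectories. Continuity follows from (a) and uniqueness. Here the states converge along with the curves: this is clear at interior points, and at boundary points the state is determined by the position and by $w$, which is uniformly Lipschitz.
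\end{proof}

\section*{Further Questions}

For generic convex tables every hyperbolic periodic trajectory has a transverse homoclinic trajectory \cite{XZ}. Theorem \ref{second} allows finitely many exceptions, and we do not know whether they occur.

It is also natural to ask whether a generic smooth table fails to be ergodic. When the outer wall is convex this follows from Lazutkin's theorem. For the other tables one would like to find an elliptic periodic trajectory, which our argument does not provide.

\end{document}
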